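\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\sys}{\rho_{\mathrm{sys}}}
\newtheorem{mainthm}{\sc Theorem}
\newtheorem{maincor}{\sc Corollary}
\newtheorem{mainprop}{\sc Proposition}
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{prop}[lem]{\sc Proposition}

\begin{document}

\title{A sharp one-sided criterion for the local systolic optimality\\ of Zoll contact forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\alpha_0$ be a Zoll contact form of period one. We show that $\alpha_0$ maximizes the systolic ratio among the $C^0$-close forms $f\alpha_0$ for which the Hessian of $f$ is bounded from above by a constant smaller than $\pi$, and that this fails for every constant larger than $\pi$. Among the consequences are: (i) the ball is not a Hausdorff-local maximizer of the systolic ratio among convex bodies, (ii) it is one among centrally symmetric bodies with any given positive lower curvature bound, (iii) in every dimension, Viterbo's inequality holds for all convex bodies invariant under a large enough cyclic subgroup of the Hopf circle.
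\end{abstract}

\section*{Introduction}

\subsection*{Local systolic maximality}

Let $M$ be a closed connected manifold of dimension $2n-1\geq3$. The systolic ratio of a contact form $\alpha$ on $M$ is
\[
\sys(\alpha):=\frac{T_{\min}(\alpha)^n}{\vol(\alpha)},\qquad \vol(\alpha):=\int_M\alpha\wedge\di\alpha^{n-1},
\]
where $T_{\min}(\alpha)$ is the least period of a closed Reeb orbit. The form is called Zoll if its Reeb flow is a free circle action. In this case $1/\sys(\alpha)$ is an integer \cite{bw58}.

\'Alvarez Paiva and Balacheff \cite{apb14} observed that only Zoll forms can be local maximizers of $\sys$. That they are local maximizers in the $C^3$-topology was proved on $S^3$ by Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{abhs18}, in dimension three by Benedetti and Kang \cite{bk21}, and in general by Abbondandolo and Benedetti \cite{ab23}. The strongest result so far is due to Abbondandolo, Benedetti and Edtmair \cite{abe25}: local maximality holds in the $C^2$-topology and fails in the $C^1$-topology.

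This leaves open the case of perturbations whose second derivatives are not small but are bounded on one side. Such perturbations arise in convex geometry. For a convex body $K\subset\C^n$, set $\sys(K):=c_{\mathrm{EHZ}}(K)^n/(n!\,\vol(K))$. The Ekeland--Hofer--Zehnder capacity $c_{\mathrm{EHZ}}$ is monotone and Hausdorff continuous, and it is the least action of a closed characteristic when $\partial K$ is smooth \cite{hz94}. Viterbo's inequality $\sys(K)\leq1$, conjectured in \cite{vit00}, holds $C^2$-near the ball by \cite{abe25}, but Haim-Kislev and Ostrover \cite{hko24} showed that it fails for a product of two pentagons. Matijevi\'c \cite[Question 6]{mat25} asked whether Zoll bodies are local maximizers for the Hausdorff distance, in general or among centrally symmetric bodies. Haim-Kislev \cite{hk25} conjectured that in the smooth case they are.

\subsection*{The main results}

Let $\alpha_0$ be a Zoll form of period $1$, and let $\Z_k$ denote the subgroup of order $k$ of its circle action. We call a Riemannian metric $g$ on $M$ \emph{adapted} if it is invariant under this action, makes the Reeb vector field orthogonal to $\ker\alpha_0$, and restricts to $\di\alpha_0(\cdot,J\cdot)$ on $\ker\alpha_0$ for some complex structure $J$. The length of the Reeb vector field is arbitrary. We fix such a metric.

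\begin{mainthm}[One-sided local systolic maximality]\label{main1}
For every $\theta<\pi$ there is $\delta>0$ such that every smooth function $f$ on $M$ with
\[
\|f-1\|_{C^0}<\delta,\qquad \nabla^2f\leq\theta g
\]
satisfies $\sys(f\alpha_0)\leq\sys(\alpha_0)$, with equality if and only if $f\alpha_0$ is Zoll.

More generally, let $k_0$ be a positive integer and $\theta<k_0\pi$. Then the same statement holds, with a single $\delta$, for all functions $f$ that are $\Z_k$-invariant for some $k\geq k_0$.
\end{mainthm}

No lower bound on $\nabla^2f$ is assumed. Every contact form that is $C^2$-close to $\alpha_0$ is diffeomorphic to one covered by this theorem (Appendix \ref{appgray}), so the systolic inequalities of \cite{ab23,abe25} are special cases. The constant $\pi$ is optimal for every Zoll form and every adapted metric.

\begin{mainthm}[Sharpness]\label{main2}
For every $\theta>\pi$ there is a sequence of smooth functions $f$, bounded in $C^2$ and converging to $1$ in $C^1$, such that $\nabla^2f\leq\theta g$ and $\sys(f\alpha_0)>\sys(\alpha_0)$.
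\end{mainthm}

The counterexamples in \cite{abhs18,abe25} rely on a strong twist inside small displaced sets. Ours come from a composition of three explicit shears.

The normal form of \cite{ab23} is not available in the setting of Theorem \ref{main1}. Instead, we show that $f\alpha_0$ lies locally above forms that are Zoll in a Lipschitz sense. To state this, set $m:=n-1$ and $\T:=\R/\Z$, let $\lambda_0$ be the radial primitive of the standard form $\omega_0$ on $\C^m$, and let $\pr:M\to B$ be the quotient by the circle action. A \emph{Darboux chart} over an open subset of $B$ is an equivariant system of coordinates $(t,x)\in\T\times\C^m$ on its preimage, with $|x|<1/2$ and $\alpha_0=\di t+\lambda_0$. Fix finitely many points $b_j\in B$ and a small $r>0$. Let $B_j(s)$ be the ball of radius $sr$ about $b_j$, and $M_j(s):=\pr^{-1}(B_j(s))$. We assume that the balls $B_j(1)$ cover $B$ and that Darboux charts $(t_j,x_j)$ are given over neighborhoods of $\overline{B_j(30)}$.

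An \emph{$(L,\epsilon)$-minorant} of a one-form $\alpha$ is a family of decompositions
\begin{equation}\label{minorant}
\alpha=\beta_j+w_j\,\di t_j,\qquad \beta_j=\di\hat t_j+\hat x_j^*\lambda_0\qquad\text{on }M_j(10),
\end{equation}
with the following properties, for some $k\geq1$:
\begin{enumerate}[(a)]
\item $(\hat t_j,\hat x_j):M_j(10)\to\T\times\C^m$ is $L$-Lipschitz and $\epsilon$-close to $(t_j,x_j)$ in $C^0$, and $(t_j,\hat x_j)$ is an $L$-bi-Lipschitz embedding;
\item $0\leq w_j\leq\epsilon$, both $w_j$ and $\hat x_j$ are $\Z_k$-invariant, and $w_j$ is $L$-Lipschitz on $\{0<t_j<1/k\}$.
\end{enumerate}

\begin{mainprop}[Zoll minorants]\label{mainprop1}
Given $\theta<k_0\pi$, the charts and $L$ can be chosen so that for every $\epsilon>0$ the following holds when $\delta$ is small enough. If $f$ is as in Theorem \ref{main1}, then $\alpha=f\alpha_0$ has a non-iterated closed orbit of period $T_*\in[1-\delta,1+\delta]$ such that $\alpha/T_*$ has an $(L,\epsilon)$-minorant.
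\end{mainprop}

\begin{mainprop}[Volume estimate]\label{mainprop2}
Given the charts and $L$, there are $\epsilon,c>0$ such that every smooth one-form $\alpha$ with $\|\di\alpha-\di\alpha_0\|_{C^0}\leq\epsilon$ that has an $(L,\epsilon)$-minorant satisfies
\[
\vol(\alpha)\geq\vol(\alpha_0)+c\sum_j\int_{M_j(2)}w_j .
\]
\end{mainprop}

Together they give $\vol(\alpha)\geq T_*^n\vol(\alpha_0)\geq T_{\min}(\alpha)^n\vol(\alpha_0)$, which is the inequality of Theorem \ref{main1}.

Proposition \ref{mainprop1} rests on a Hamilton--Jacobi inequality for generating functions. The corresponding equation was used near the identity by Bialy and Polterovich \cite{bp94}. We combine it with Clarke's duality \cite{cla79} and with the Lasry--Lions regularization \cite{ll86}, in the spirit of Bernard's construction of $C^{1,1}$ subsolutions \cite{ber07} and of the convex envelope method of \cite{all97}. The forms $\beta_j$ do not agree on overlaps. Proposition \ref{mainprop2} is proved by showing that the resulting error is superlinear in the $L^1$-norms of the $w_j$.

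\subsection*{Three applications to convex bodies}

Here $B^{2n}\subset\C^n$ is the unit ball, $n\geq2$, and $\Z_k$ acts by the $k$-th roots of unity.

\paragraph{A curvature threshold.} The first application disproves the conjecture of \cite{hk25} recalled above and answers the general case of the question of \cite{mat25} in the negative.

\begin{maincor}\label{cor1}
If $\kappa>1/2$, then $\sys(K)\leq1$ for all smooth convex bodies with principal curvatures at least $\kappa$ that are Hausdorff close enough to $B^{2n}$. If $\kappa<1/2$, there are smooth convex bodies with principal curvatures in a fixed interval $[\kappa,C]$ that converge to $B^{2n}$ in $C^1$ and have $\sys(K)>1$.
\end{maincor}

\paragraph{Central symmetry.} For centrally symmetric bodies any positive curvature bound suffices. Let $\varsigma(\delta)$ be the supremum of $\sys$ over the convex bodies within Hausdorff distance $\delta$ of $B^{2n}$, and $\varsigma_{\mathrm{sym}}(\delta)$ the supremum over the centrally symmetric ones.

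\begin{maincor}\label{cor2}
For every $\kappa>0$, we have $\sys(K)\leq1$ for all smooth convex bodies $K=-K$ with principal curvatures at least $\kappa$ that are Hausdorff close enough to $B^{2n}$. Moreover, $\varsigma_{\mathrm{sym}}(\delta)=1+o(\delta)$ as $\delta\to0$, whereas $\varsigma(\delta)\geq1+c\delta$ for some $c>0$.
\end{maincor}

\paragraph{Finite symmetry.} Viterbo's inequality is known for bodies invariant under the whole circle, by an argument of Ostrover \cite{ghr22}. The first result for a finite group was obtained recently by Chaidez and Tanny \cite{ct26}, for the quaternion group in dimension four. The uniformity of $\delta$ in Theorem \ref{main1} gives such a result in every dimension.

\begin{maincor}\label{cor3}
There is a Hausdorff neighborhood of $B^{2n}$ in which every convex body that is $\Z_k$-invariant for some $k\geq3$ satisfies $\sys(K)\leq1$. Moreover, there is $k(n)$ such that every $\Z_k$-invariant convex body in $\C^n$ with $k\geq k(n)$, whether close to a ball or not, satisfies $\sys(K)\leq1$.
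\end{maincor}

We do not decide the endpoint $\theta=\pi$, at which our Lipschitz bounds degenerate. Centrally symmetric bodies without a curvature bound lie exactly at the corresponding endpoint $\theta=2\pi$, $k=2$. For them Viterbo's inequality remains open, even near the ball, and we only obtain the bound $1+o(\delta)$.

\numberwithin{equation}{section}

\section{A few facts about forms and charts}

This section collects conventions and elementary identities. We write $u\cdot v$ for the Euclidean product, so that $\omega_0(u,v)=iu\cdot v$, and $\ball(x,s)$ for Euclidean balls. The Hamiltonian equation of $H$ is $\dot x=i\nabla H_t(x)$, and the action of a $1$-periodic orbit is
\[
\mathscr A_H(x):=\int_0^1\big(H_t(x)-\lambda_0(\dot x)\big)\,\di t .
\]
The constants $C,c>0$ may change from line to line. They never depend on $f$, $k$, $\delta$ or $\epsilon$.

We shall use pull-backs of smooth forms by Lipschitz maps. They have bounded measurable coefficients and are weak$^*$ limits of the pull-backs by the mollified maps. Hence the Leibniz rule and Stokes' theorem apply to them.

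Let $\Sigma_l$ be the sum of all monomials of degree $l$ in its arguments. For one-forms $\alpha,\beta$ set
\[
\mathscr T(\alpha,\beta):=(\alpha-\beta)\wedge\Sigma_m(\di\alpha,\di\beta).
\]
Then $\int_M\mathscr T(\alpha,\beta)=\vol(\alpha)-\vol(\beta)$. Since $\Sigma_m(a,b)-\Sigma_m(a,b')=(b-b')\Sigma_{m-1}(a,b,b')$, we also have
\begin{equation}\label{cocycle}
\mathscr T(\alpha,\gamma)-\mathscr T(\alpha,\beta)-\mathscr T(\beta,\gamma)=\di\big[(\alpha-\beta)\wedge(\beta-\gamma)\wedge\Sigma_{m-1}(\di\alpha,\di\beta,\di\gamma)\big].
\end{equation}

By Darboux's theorem on $B$, every fiber is the circle $\{x=0\}$ of a Darboux chart in which $g=|\di x|^2+a\,\di t^2$ along this circle, for some $a>0$.

\begin{lem}\label{model}
Let $\|f-1\|_{C^1}\leq\epsilon$ be small. On a slightly smaller Darboux chart, $(t,y):=(t,\sqrt f\,x)$ are coordinates, $C\epsilon$-close to $(t,x)$ in $C^1$, in which
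\[
f\alpha_0=(1-H)\,\di t+\lambda_0,\qquad H(t,y):=1-f(t,x).
\]
The closed Reeb orbits winding once around the fiber are the graphs of the $1$-periodic orbits of $H$, and their period is $1-\mathscr A_H$. If $f$ increases, then $H$ decreases. If $D^2f\leq\theta_0|\di x|^2+\Lambda_0\di t^2$ with $\theta_0,\Lambda_0>0$, then $D^2H\geq-(\theta_0+C\epsilon)|\di y|^2-(\Lambda_0+C\epsilon)\di t^2$.
\end{lem}

\begin{proof}
The first assertions follow from $(\sqrt f\,x)^*\lambda_0=f\lambda_0$. The number $1-H(t,y)$ is the zero of the increasing function $s\mapsto s-f(t,y/\sqrt s)$, which gives the monotonicity. Finally, $1-H=f\circ\Phi$ with $\Phi(t,y)=(t,y/\sqrt{1-H})$ and $\di\Phi=I+O(\epsilon)$. Differentiating twice gives $-\mu\,D^2H=D^2f[\di\Phi,\di\Phi]+O(\epsilon)$ with a scalar function $\mu=1+O(\epsilon)$.
\end{proof}

\section{The variational principle}

Our aim here is to detect the periodic orbit of largest action as the maximum of a function on $\C^m$. Fix $0<\theta_1<\nu<k_0\pi$, $\Lambda>0$, and $\bar t>1/k_0$ with $\nu\bar t<\pi$. Let $k\geq k_0$ and $\tau:=1/k$. A smooth function $H:\R\times\C^m\to\R$ is \emph{admissible} if it is $\tau$-periodic in $t$, constant for $|x|\geq1$, and satisfies
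\[
\|H\|_{C^1}\leq\epsilon,\qquad D^2H\geq-\theta_1|\di x|^2-\Lambda\,\di t^2,
\]
where $\epsilon$ is small. The curve $x(t)$ is an orbit of $H$ if and only if $X(t)=e^{i\nu t}x(t)$ is an orbit of
\[
G_t(X):=\tfrac\nu2|X|^2+H_t(e^{-i\nu t}X).
\]
Since $\theta_1<\nu$, the functions $G_t$ are uniformly convex, and there is a constant $\Lambda'$ such that
\begin{equation}\label{joint}
G+\tfrac{\Lambda'}2t^2\ \text{ is convex in }(t,X).
\end{equation}
Moreover, $|\partial_tG|\leq C$. The Legendre transform $G_t^*$ therefore satisfies $|\partial_tG^*|\leq C$ and $\partial_t^2G^*\leq\Lambda'$. For $t\in[0,\bar t]$, $Q\in\C^m$ and $v\in L^2([0,t],\C^m)$, define
\[
\Psi(t,Q,v):=\int_0^t\Big(v\cdot\big(Q+\tfrac12\mathscr K_tv\big)-G_s^*(v)\Big)\di s,\qquad
\mathscr K_tv(s):=\frac i2\Big(\int_0^sv-\int_s^tv\Big),
\]
and $S(t,Q):=\sup_v\Psi(t,Q,v)$. The function $S$ is convex in $Q$ and vanishes at $t=0$.

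The operator $\mathscr K_t$ inverts $-i\,\di/\di s$ with antiperiodic boundary conditions. It is thus compact and symmetric, of norm $t/\pi<1/\nu$. As $G^*_s(v)\geq|v|^2/2\nu-\epsilon$, the supremum is attained. For a maximizer $v$, the curve $X:=Q+\mathscr K_tv$ satisfies
\[
v=\nabla G_s(X),\qquad\dot X=iv,\qquad X(0)+X(t)=2Q .
\]
Hence $x(s)=e^{-i\nu s}X(s)$ is an orbit of $H$. It has speed at most $\epsilon$, so it stays within $C\epsilon$ of $2Q/(1+e^{i\nu t})$. In particular, maximizers are uniformly bounded when $Q$ is bounded. For $H=0$ one finds $S=S^0:=\tan(\nu t/2)|Q|^2$, and in general $|S-S^0|\leq\bar t\epsilon$.

For $t_0\leq t$ and $P:=\int_{t_0}^tv$, splitting the integral gives
\begin{equation}\label{split}
\Psi(t,Q,v)=\Psi\big(t_0,Q-\tfrac i2P,v\big)+P\cdot Q-\int_{t_0}^tG_s^*(v)\,\di s+O\big((t-t_0)^2\sup|v|^2\big).
\end{equation}
The error vanishes if $v$ is constant on $[t_0,t]$. Therefore, for all $v\in\C^m$ and $h\geq0$,
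\begin{equation}\label{dpp}
S\big(t+h,Q+\tfrac{ih}2v\big)\geq S(t,Q)+h\,v\cdot Q-\int_t^{t+h}G_s^*(v)\,\di s .
\end{equation}

\begin{lem}\label{varprin}
The continuous function $\mathscr E_H(x):=k\,(S-S^0)\big(\tau,\tfrac12(1+e^{i\nu\tau})x\big)$ has the following properties.
\begin{enumerate}[(i)]
\item If $H,H'$ are admissible and $H\leq H'$ on $\R\times\ball(x,C\epsilon)$, then $\mathscr E_H(x)\leq\mathscr E_{H'}(x)$. If $H$ is constant, then $\mathscr E_H=H$.
\item Every $\tau$-periodic orbit $x(\cdot)$ satisfies $\mathscr A_H(x)\leq\mathscr E_H(x(0))$.
\item If $x$ maximizes $\mathscr E_H$, then $\ball(x,C\epsilon)$ contains a $\tau$-periodic orbit of action $\mathscr E_H(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $v$ be a maximizer for $H$, with curve $X$. The supremum defining $(G_s')^*(v(s))$ is attained within $C\epsilon$ of $v(s)/\nu$, hence within $C\epsilon$ of $X(s)$. There $G_s\leq G'_s$, so $(G_s')^*(v(s))\leq G_s^*(v(s))$ and $\Psi'\geq\Psi$ at $v$. The second assertion is clear.

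(ii) Set $X=e^{i\nu s}x$, $v=-i\dot X$, $Q=\frac12(X(0)+X(\tau))$ and $P=\int_0^\tau v$. Then $X=Q+\mathscr K_\tau v$ and $G_s^*(v)=v\cdot X-G_s(X)$, whence
\[
\Psi(\tau,Q,v)=\int_0^\tau\big(H_s(x)-\lambda_0(\dot x)\big)\,\di s+\tfrac12P\cdot Q .
\]
The condition $x(\tau)=x(0)$ is equivalent to $P=\nabla_QS^0(\tau,Q)$, and it implies $\frac12P\cdot Q=S^0(\tau,Q)$. This proves (ii).

(iii) Let $Q$ correspond to $x$ and let $v$ be a maximizer. The function $\Psi(\tau,\cdot,v)-S^0(\tau,\cdot)$ has a maximum at $Q$, so $P=\nabla_QS^0(\tau,Q)$. The computation above applies.
\end{proof}

\section{Zoll minorants}

We now prove Proposition \ref{mainprop1}. The key point is to replace $S$ by a supersolution of the Hamilton--Jacobi equation whose second derivatives are bounded independently of $H$.

\begin{lem}\label{super}
Let $H$ be admissible with $\mathscr E_H\leq0$. There is a function $\hat S$ on $[0,\tau]\times\ball(0,3)$ which is convex in $Q$ and satisfies
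\begin{gather*}
\partial_t\hat S\geq G_t\big(Q+\tfrac i2\nabla_Q\hat S\big),\qquad\hat S(0,\cdot)=0,\qquad\hat S(\tau,\cdot)\leq S^0(\tau,\cdot),\\
\|\hat S\|_{C^{1,1}}\leq C,\qquad\|\hat S-S^0\|_{C^1}\leq C\sqrt\epsilon .
\end{gather*}
\end{lem}

\begin{proof}
Add $\Lambda't^2/2$ to $G$ and $\Lambda't^3/6$ to $S$ and $S^0$. This affects neither the statement nor \eqref{split} and \eqref{dpp}, and by \eqref{joint} it makes $G$ jointly convex. We write $y=(t,Q)$ and work on $\mathscr D:=[0,\bar t]\times\overline{\ball(0,4)}$.

\emph{Step 1: Semiconvexity.} After rescaling time, $S$ is the supremum over $\{u:\sup|u|\leq C\}$ of the functions
\[
t\int_0^1u\cdot Q\,\di s+\frac{t^2}2\int_0^1u\cdot\mathscr K_1u\,\di s-t\int_0^1G^*_{ts}(u(s))\,\di s .
\]
They are $C$-Lipschitz and their Hessians in $y$ are at least $-CI$. So $S$ is Lipschitz and $S+C|y|^2$ is convex.

\emph{Step 2: Barriers.} Let $t_0\in\{0,\tau\}$, so that $S(t_0,\cdot)\leq S^0(t_0,\cdot)$. Set $X(Q):=Q+\frac i2\nabla_QS^0(t_0,Q)$ and $e(Q):=G_{t_0}(X(Q))$. We claim that on $\mathscr D$
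\[
S(t,Q)\leq S^0(t_0,Q)+(t-t_0)e(Q)+C(t-t_0)^2 .
\]
For $t>t_0$, apply \eqref{split} to a maximizer, expand $S^0(t_0,Q-\frac i2P)$ to first order in $P$, and use $v\cdot X-G_s^*(v)\leq G_s(X)$. For $t<t_0$, apply \eqref{dpp} with $h=t_0-t$ and $v=\nabla G_{t_0}(X(Q))$.

As $e$ is Lipschitz, there is a constant $\Gamma_0$ with the following property. For each $y_0=(t_0,Q_0)\in\mathscr D$, the polynomial $\Pi_0$ with Hessian $\Gamma_0I$, value $S^0(y_0)$ and gradient $(e(Q_0),\nabla_QS^0(y_0))$ at $y_0$ lies above $S$ on $\mathscr D$.

\emph{Step 3: The envelope.} Fix $\Gamma>\Gamma_0$ with $D^2S^0\leq(\Gamma-1)I$ on $\mathscr D$. Let $\hat S$ be the infimum of the polynomials with Hessian $\Gamma I$ lying above $S$ on $\mathscr D$. In other words, $\hat S-\frac\Gamma2|y|^2$ is the concave envelope of $S-\frac\Gamma2|y|^2$. Then $S\leq\hat S\leq S^0+\bar t\epsilon$, and Step 2 gives the assertions at $t=0$ and $t=\tau$.

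Fix $t'\in(1/k_0,\bar t)$ and let $y\in(0,t')\times\ball(0,3)$. The infimum at $y$ is attained by a polynomial $\Pi$, and $y=\sum\mu_ly_l$ is a convex combination of points at which $\Pi=S$. The function $\Pi-S^0$ has Hessian at least $I$, is at least $-\bar t\epsilon$ on $\mathscr D$, and is at most $\bar t\epsilon$ at $y$ and $y_l$. Evaluating it at the midpoint gives $|y-y_l|\leq C\sqrt\epsilon$. Thus $y_l=(t_l,Q_l)$ has $t_l<\bar t$ and $|Q_l|<4$. Differentiating \eqref{dpp} at $h=0$ and maximizing over $v$, we get
\begin{equation}\label{contact}
\partial_t\Pi(y_l)\geq G_{t_l}\big(Q_l+\tfrac i2\nabla_Q\Pi(y_l)\big).
\end{equation}
Suppose $t_l=0$. Then $\nabla_Q\Pi(y_l)=0$, and \eqref{contact} shows that $\Pi$ lies strictly above the barrier $\Pi_0$ at $y_l$, except at $y_l$ itself. So $y_l$ is the only contact point and $y=y_l$, which is absurd. Hence all the $y_l$ are interior points.

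For small $h\in\R\times\C^m$, the concavity of $\hat S-\frac\Gamma2|y|^2$ now yields
\[
\hat S(y+h)-\hat S(y)\geq\sum\mu_l\big(S(y_l+h)-S(y_l)\big).
\]
Adding the inequalities for $\pm h$, we see that $\hat S$ inherits from $S$ the convexity in $Q$ and the semiconvexity in $y$. Being also semiconcave, it is $C^{1,1}$ with a uniform bound, and $\nabla\hat S(y)=\nabla\Pi(y)$. Since $\nabla\Pi$ is affine and $G$ is jointly convex, averaging \eqref{contact} gives the differential inequality. The $C^1$-estimate follows by interpolation on $[0,t']\times\ball(0,3)$.
\end{proof}

\begin{lem}\label{localzoll}
Let $H$ be admissible with $\mathscr E_H\leq0$. On $\T\times\ball(0,1)$ we have
\[
\lambda_0-H\,\di t=\hat x^*\lambda_0+\di\varphi+w\,\di t,
\]
where $\hat x$, $\varphi$ and $w\geq0$ are $\tau$-periodic in $t$ and $|\hat x-x|+|\varphi|+w\leq C\sqrt\epsilon$. The map $(t,\hat x)$ is $C$-bi-Lipschitz, $\varphi$ is $C$-Lipschitz, and $w$ is $C$-Lipschitz on $\{0<t<\tau\}$.
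\end{lem}

\begin{proof}
For a $C^{1,1}$ function $F(t,Q)$ which is convex in $Q$, set $X_F^\pm:=Q\pm\frac i2\nabla_QF$ and $\varphi_F:=\frac12Q\cdot\nabla_QF-F$. A direct computation gives
\begin{equation}\label{gen}
(X_F^+)^*\lambda_0-(X_F^-)^*\lambda_0=\di\varphi_F+\partial_tF\,\di t .
\end{equation}
If $A\geq0$ is symmetric, then $I\pm\frac i2A$ is invertible. Indeed, $v\pm\frac i2Av=0$ implies $v\cdot Av=0$, hence $Av=0$ and $v=0$. By compactness the inverse is bounded in terms of $\|A\|$. Taking for $A$ the average of $D^2_QF$ along a segment, we see that $(t,X_F^\pm)$ is bi-Lipschitz, with a constant depending only on $\|F\|_{C^{1,1}}$.

We apply this to $\hat S$ and to
\[
\check S(t,Q):=S^0(\tau,Q)+kt\,(\hat S-S^0)(\tau,Q),\qquad t\in[0,\tau].
\]
The function $\check S$ is convex in $Q$, and $\partial_t\check S\leq0$ is the average of $\partial_t(\hat S-S^0)$ over $[0,\tau]$. So $\|\check S\|_{C^{1,1}}\leq C$ and $|\partial_t\check S|\leq C\sqrt\epsilon$, uniformly in $k$. For fixed $t$ define
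\[
Y_t:=X^-_{\hat S}\circ(X^+_{\hat S})^{-1}\circ e^{i\nu t},\qquad Z_t:=e^{-i\nu\tau}X^+_{\check S}\circ(X^-_{\check S})^{-1}.
\]
With $S^0$ in place of $\hat S$ both maps would be the identity. By Lemma \ref{super} and a degree argument, they are defined on $\ball(0,2)$ and $C\sqrt\epsilon$-close to the identity. Moreover, $Y_0=Z_0=\mathrm{id}$ and $Z_\tau\circ Y_\tau=\mathrm{id}$. As $(e^{i\nu t}x)^*\lambda_0=\lambda_0+\frac\nu2|x|^2\di t$, identity \eqref{gen} becomes
\[
\lambda_0-H\,\di t=Y^*\lambda_0+\di\varphi_{\hat S}+\big(\partial_t\hat S-G_t(X^+_{\hat S})\big)\di t,\qquad
\lambda_0=Z^*\lambda_0-\di\varphi_{\check S}-\partial_t\check S\,\di t,
\]
with all functions evaluated at the corresponding points $Q$. Pull back the second identity by $(t,Y)$ and insert it into the first. This gives the claim on $[0,\tau]$, with $\hat x=Z_t\circ Y_t$ and $\varphi=\varphi_{\hat S}-\varphi_{\check S}$. At $t=0$ and $t=\tau$ we have $\hat x=x$ and $\varphi=0$, so we can extend periodically.
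\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop1}]
We may assume $\theta>0$. Fix $\theta<\theta_0<\theta_1<\nu<k_0\pi$. Cover $M$ by finitely many small Darboux charts in which $\theta g\leq\theta_0|\di x|^2+\Lambda_0\di t^2$. Take $r$ so small that each closed ball of radius $30r$ lies in one of them, and then choose the points $b_j$. We identify subsets of $B$ with their images in the charts. Taylor's formula along geodesics gives $|\di f|\leq2\sqrt{\theta\delta}$.

Let $p_j:B\to[0,1]$ be smooth, equal to $0$ on $B_j(11)$ and to $1$ outside $B_j(12)$. Set $\eta:=\sqrt\delta$ and $\alpha_j:=(f+\eta\,p_j\circ\pr)\alpha_0$. Whenever $B_j(16)\subset B_l(30)$, let $H_{jl}$ be the Hamiltonian of $\alpha_j$ in the $l$-th chart, interpolated to the constant $-\eta$ between $B_j(14)$ and $B_j(15)$ by a fixed cut-off function. By Lemma \ref{model}, it is admissible with $C\sqrt\delta$ in place of $\epsilon$. Write $\mathscr E_{jl}:=\mathscr E_{H_{jl}}$.

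Lemma \ref{varprin}(i) gives $\mathscr E_{jl}\leq\delta$ everywhere, $\mathscr E_{jl}(b_j)\geq-\delta$, and $\mathscr E_{jl}\leq\delta-\eta$ outside $B_j(12.5)$. So the maximum of $\mathscr E_{jl}$ is attained, and only in $B_j(12.5)$. Let $T_j$ be the least period of a $\Z_k$-invariant closed orbit of $\alpha_j$ in $M_j(13)$ winding once around the fiber. By Lemma \ref{varprin}(ii) and (iii),
\[
\max\mathscr E_{jl}=1-T_j,
\]
and the right-hand side does not depend on the chart.

Choose $j$ with $T_j=T_*:=\min_lT_l$. Let $x$ be a maximizer of $\mathscr E_{jj}$ and choose $l$ with $x\in B_l(1)$. Near $x$ we have $\alpha_l=\alpha\leq\alpha_j$, hence $H_{lj}\geq H_{jj}$. Therefore
\[
1-T_l\geq\mathscr E_{lj}(x)\geq\mathscr E_{jj}(x)=1-T_*\geq1-T_l .
\]
So $x$ maximizes $\mathscr E_{lj}$. The orbit given by Lemma \ref{varprin}(iii) lies where $\alpha_l=\alpha$. It is thus a non-iterated closed orbit of $\alpha$, of period $T_*\in[1-\delta,1+\delta]$.

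Now repeat the construction with $f/T_*$ and $\eta/T_*$ in place of $f$ and $\eta$. All periods get divided by $T_*$, so $\mathscr E_{jj}\leq0$ for every $j$. On $M_j(10)$ we have $\alpha/T_*=(1-H_{jj})\di t_j+\lambda_0$ in the coordinates of Lemma \ref{model}. Lemma \ref{localzoll} yields \eqref{minorant} with $\hat t_j:=t_j+\varphi$.
\end{proof}

\section{The volume estimate}

This section contains the proof of Proposition \ref{mainprop2}. We begin with two lemmas about maps that are almost constant along the circles of $N:=\T\times U$, where $U\subset\C^m$ is a bounded open set. For $\varrho\in(0,1]$, let $U_\varrho$ be the set of points of $U$ at distance more than $\varrho$ from $\partial U$. Given $E\in(0,1/2)$, we say that a $C$-Lipschitz map $z:N\to\R^d$ is \emph{$E$-invariant} if
\[
\Big|\int_Nb\cdot\partial_tz\Big|\leq CE\,\|b\|_{C^{0,1}}
\]
for all compactly supported Lipschitz maps $b:N\to\R^d$. Let $Z_x$ be the convex hull of $z(\T\times\{x\})$.

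\begin{lem}\label{holder}
If $z$ is $E$-invariant, then for $h\in[0,1]$
\[
\int_{\T\times U_\varrho}|z(t+h,x)-z(t,x)|^2\leq C\varrho^{-1}hE,\qquad
\sup_{x\in U_\varrho}\mathrm{diam}\,Z_x\leq C\varrho^{-1}E^{1/(2n+1)} .
\]
\end{lem}

\begin{proof}
Let $\psi\geq0$ be a cut-off function on $U$ equal to $1$ on $U_{\varrho/2}$, and
\[
b(t,x):=\psi(x)\int_{t-h}^t\big(z(s+h,x)-z(s,x)\big)\,\di s .
\]
Then $\|b\|_{C^{0,1}}\leq Ch/\varrho$, and $\int b\cdot\partial_tz=\int\psi\,|z(t+h,x)-z(t,x)|^2$ by Fubini's theorem. This proves the first bound, even on $U_{\varrho/2}$. If $|z(t+h,x)-z(t,x)|=a$ at a point of $\T\times U_\varrho$, this quantity is at least $a/2$ on a ball of radius $ca\varrho$. So $a^2(a\varrho)^{2n-1}\leq CE/\varrho$.
\end{proof}

\begin{lem}\label{local}
Let $\mathscr O\subset\R^d$ be open. Let $\omega$ be a closed two-form on $\mathscr O$ with $\omega^n=0$ and $\mu$ a one-form, both of $C^2$-norm at most $C$. Set $\Omega:=\omega+\di\mu$ and let $\Upsilon$ be a smooth primitive of $\Omega^n$. Let $z$ be $E$-invariant, with $Z_x\subset\mathscr O$ for all $x$, and assume
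\[
z^*\omega=\omega_0,\qquad\|z^*\mu\|_{L^1}\leq CE,\qquad|z^*\mu|\leq\ell,\qquad\mathrm{diam}\,Z_x\leq\ell,\qquad|\Upsilon|\leq\ell\ \text{ on }Z_x .
\]
If the function $\chi$ on $\mathscr O$ vanishes on $Z_x$ for all $x\notin U_\varrho$, then
\[
\Big|\int_Nz^*\Big(\chi\,\big(\Upsilon-\mu\wedge\Sigma_m(\Omega,\omega)\big)\Big)\Big|\leq C\varrho^{-1}\|\chi\|_{C^2}\,\ell\,E\,|\log E| .
\]
\end{lem}

\begin{proof}
Extend $z$ to a Lipschitz map on $[0,1]\times N$ by
\[
\hat z(\sigma,t,x):=\int_0^1z(t+s\sigma,x)\,\di s\in Z_x .
\]
This map equals $z$ at $\sigma=0$ and is independent of $t$ at $\sigma=1$. For fixed $\sigma$, Lemma \ref{holder} bounds the squared $L^2$-norms of $\partial_t\hat z$ and $\partial_\sigma\hat z$ on $\T\times U_\varrho$ by $C\min\{1,E/(\varrho\sigma)\}$. Hence
\begin{equation}\label{dirichlet}
\int_{[0,1]\times\T\times U_\varrho}|\partial_\sigma\hat z|\,|\partial_t\hat z|\leq C\varrho^{-1}E|\log E| .
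\end{equation}
Choose $t_0$ such that $\bar z(x):=z(t_0,x)$ satisfies $|\bar z^*\mu|\leq\ell$ almost everywhere. Let $a$ be the integral of $\mu$ along the segment from $\bar z$ to $\hat z$, and set $\hat\mu:=\hat z^*\mu-\di a$. By Cartan's homotopy formula, $\hat\mu-\bar z^*\mu$ is the pull-back by $(\bar z,\hat z)$ of a one-form of size $C\ell$. The form
\[
\Xi:=\hat z^*\Upsilon-\hat\mu\wedge\hat z^*\Sigma_m(\Omega,\omega)
\]
is closed, because $(\Omega-\omega)\wedge\Sigma_m(\Omega,\omega)=\Omega^n$, and it vanishes on $\{\sigma=1\}$. The top-degree form $\di(\chi\circ\hat z)\wedge\Xi$ is bounded by $C\|\chi\|_{C^1}\ell\,|\partial_\sigma\hat z|\,|\partial_t\hat z|$. By Stokes' theorem and \eqref{dirichlet}, the integral of $(\chi\circ z)\,\Xi$ over $\{\sigma=0\}$ obeys the desired bound.

It remains to estimate $\int_N(\chi\circ z)\,\di a\wedge z^*\Sigma_m(\Omega,\omega)$. On $N$ we have $|a|+|\di a|\leq C\ell$. Write $\Sigma_m(\Omega,\omega)=n\omega^m+\di\mu\wedge\Sigma'$, where $\Sigma'$ is a polynomial in $\Omega$ and $\omega$. Integration by parts turns the integral into
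\[
-n\int_Na\,\di(\chi\circ z)\wedge\omega_0^m\ \pm\int_N\di(\chi\circ z)\wedge\di a\wedge z^*(\mu\wedge\Sigma').
\]
The first term is at most $C\varrho^{-1}\|\chi\|_{C^2}\ell E$ by $E$-invariance. The second is at most $C\|\chi\|_{C^1}\ell E$.
\end{proof}

From now on $\alpha$ is as in Proposition \ref{mainprop2}, with $\epsilon$ small. We use $(t_j,\hat x_j)$ as Lipschitz coordinates on $M_j(10)$. By a degree argument, their image contains $\T\times x_j(B_j(9.5))$. In these coordinates $\di\beta_j=\omega_0$. We record three facts.

First, $\di t_j\wedge\di\beta_j=\di t_j\wedge\di\alpha$ almost everywhere, so
\begin{equation}\label{positive}
\mathscr T(\alpha,\beta_j)=n\,w_j\,\di t_j\wedge\di\alpha^m,
\end{equation}
which is comparable to $w_j\,\alpha_0\wedge\di\alpha_0^m$.

Second, $\di\hat x_i\wedge\di\beta_i^m=0$ and $\di\beta_j^m-\di\beta_i^m=\di(\beta_j-\beta_i)\wedge\Sigma_{m-1}(\di\beta_i,\di\beta_j)$. Integrating by parts, we get for $b$ compactly supported in $M_i(10)\cap M_j(10)$
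\begin{equation}\label{almost}
\Big|\int b\;\di\hat x_i\wedge\di\beta_j^m\Big|\leq C\|b\|_{C^{0,1}}\int_{\mathrm{supp}\,b}(w_i+w_j).
\end{equation}
Moreover,
\begin{equation}\label{phases}
\di(\hat t_i-\hat t_l)=\hat x_l^*\lambda_0-\hat x_i^*\lambda_0+w_l\,\di t_l-w_i\,\di t_i .
\end{equation}
Thus a fixed smooth function of the $\hat x_i$ and the $\hat t_i-\hat t_l$ is $E$-invariant, if $E$ bounds the integrals of $w_j$ and of the $w_i$ involved.

Third, if $w_j=a$ at some point, then by (b) we have $w_j\geq a/2$ on a set of measure at least $c(a\varrho)^{2n-1}$ within distance $\varrho$ of the $\Z_k$-orbit of that point. So if the integral of $w_j$ over a $\Z_k$-invariant open set is at most $E$, then at distance $\varrho$ from the boundary of this set
\begin{equation}\label{supw}
w_j\leq C\varrho^{-1}E^{1/(2n+1)} .
\end{equation}

Set $\gamma:=1/(2n+2)$. The next lemma allows us to absorb the errors made near the boundaries of the charts.

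\begin{lem}\label{compare}
We have $\sum_j\int_{M_j(9)}w_j\leq C\sum_j\int_{M_j(2)}w_j$.
\end{lem}

\begin{proof}
Let $b\in\overline{B_j(9)}\cap B_i(1)$. In the coordinates $(t_j,\hat x_j)$, set $N^s:=\T\times\ball(x_j(b),s)$. Fix $s_0>0$, independent of $\alpha$, such that $N^{2s_0}\subset M_j(10)\cap M_i(2)$. Define
\[
E(s):=\int_{N^s}(w_i+w_j),\qquad A:=\int_{M_i(2)}w_i .
\]
By compactness, it is enough to prove $E(s_0)\leq CA$. We may assume $E(s_0)>0$.

Consider $z:=(\hat x_j,\hat x_i,\hat t_i-\hat t_j)$, with the last component lifted to $\R$. On the target, with coordinates $(x,x',u)$, take $\omega:=x^*\omega_0$ and $\mu:=\di u+x'^*\lambda_0-x^*\lambda_0$. Then $z^*\mu=\beta_i-\beta_j$ and $\Omega^n=0$, so we can take $\Upsilon=0$.

Let $s_0\leq s<s+3\varrho\leq2s_0$ and $E:=E(s+3\varrho)$. By \eqref{almost}--\eqref{supw} and Lemma \ref{holder}, Lemma \ref{local} applies on $N^{s+2\varrho}$ with $\ell=C\varrho^{-1}E^{1/(2n+1)}$. Let $\chi(x)\in[0,1]$ be equal to $1$ on $N^s$ and supported in $N^{s+\varrho}$, with $\|\chi\|_{C^2}\leq C\varrho^{-2}$. We obtain
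\[
\Big|\int\chi\,\mathscr T(\beta_i,\beta_j)\Big|\leq C\varrho^{-4}E^{1+\gamma}.
\]
By \eqref{cocycle}, the same bound holds with $\mathscr T(\alpha,\beta_j)-\mathscr T(\alpha,\beta_i)$ in place of $\mathscr T(\beta_i,\beta_j)$. Then \eqref{positive} gives
\[
E(s)\leq CA+C\varrho^{-4}E(s+3\varrho)^{1+\gamma}.
\]
We conclude by De Giorgi's iteration. The numbers $E_l:=E(s_0+2^{-l}s_0)\geq E(s_0)$ satisfy $E_{l+1}\leq CA+C\,16^lE_l^{1+\gamma}$. If $E(s_0)>2CA$, then $E_{l+1}\leq2C\,16^lE_l^{1+\gamma}$ for all $l$. Since $E_0\leq C\epsilon$ is small, this forces $E_l\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop2}]
Let $E\in(0,1/2)$ be an upper bound for $\sum_j\int_{M_j(9)}w_j$, with $E\leq C\epsilon$, and let $\ell:=CE^{1/(2n+1)}$. By \eqref{supw}, $w_j\leq\ell$ on $M_j(8)$.

\emph{Step 1: A map to a sphere.} We imitate the construction of universal connections \cite{nr61}. Let $s_j\geq0$ be smooth on $\C^m$, positive on $x_j(\overline{B_j(6)})$ and supported in $x_j(B_j(7))$. Set $\zeta(x):=(x,\sqrt{1/\pi-|x|^2})\in\C^n$ and
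\[
W:=(W_j)_j,\qquad W_j:=\sqrt{r_j}\;e^{2\pi i\hat t_j}\zeta(\hat x_j),\qquad r_j:=\frac{s_j(\hat x_j)^2}{\sum_ls_l(\hat x_l)^2}.
\]
Then $W$ is a $C$-Lipschitz map from $M$ to the sphere $\mathbb S:=\{\pi|W|^2=1\}$, and
\[
\alpha':=W^*\lambda_0=\sum_jr_j\beta_j .
\]
Both $\alpha-\alpha'$ and $\alpha'-\beta_j$ are bounded by $C\sum_iw_i\mathbf 1_{M_i(8)}$, the latter on $M_j(8)$.

Let $\varpi(W):=WW^*$ be the Hopf map, with values in the space $\R^d$ of Hermitian matrices, and set $z:=\varpi\circ W$. The same formulas with $(t_j,x_j)$ in place of $(\hat t_j,\hat x_j)$ define a smooth equivariant map $W^0$ with $(W^0)^*\lambda_0=\alpha_0$. It is $C\epsilon$-close to $W$ and covers an embedding $\iota:B\to\R^d$. Let $\mathscr O$ be a thin tubular neighborhood of $\iota(B)$, with projection $\Pi:\mathscr O\to B$. We extend objects from the projective space $\varpi(\mathbb S)$ to $\mathscr O$ by the nearest point retraction. In particular, we get a closed two-form $\Omega$ on $\mathscr O$ with $\varpi^*\Omega=\di\lambda_0$.

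Where the last coordinate of its $j$-th block does not vanish, a point of $\mathbb S$ has $j$-th block $s\,e^{2\pi iu}\zeta(\xi)$ with unique $s>0$, $u\in\T$ and $\xi\in\C^m$. The map $\xi$ and the form $\lambda_0-\di u-\xi^*\lambda_0$ descend under $\varpi$. We obtain fixed smooth objects $\xi_j$ and $\mu_j$ on $\Pi^{-1}(B_j(6))$ with
\[
\xi_j\circ z=\hat x_j,\qquad z^*\mu_j=\alpha'-\beta_j,\qquad\Omega=\xi_j^*\omega_0+\di\mu_j .
\]
By \eqref{almost} and \eqref{phases}, $z$ is $E$-invariant in the coordinates $(t_j,\hat x_j)$ over $x_j(B_j(8))$. By Lemma \ref{holder}, $\mathrm{diam}\,Z_x\leq C\ell$ over $x_j(B_j(7))$.

\emph{Step 2: A small primitive of $\Omega^n$.} Let $F_j$ be a smooth $C$-Lipschitz map that is $\ell$-close to $x\mapsto z(0,x)$, in these coordinates. Let $\psi_j:B\to[0,1]$ be smooth, equal to $1$ on $B_j(2)$ and supported in $B_j(3)$. Define
\[
P_j(y):=y+\psi_j(\Pi y)\big(F_j(\xi_j(y))-y\big).
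\]
This map is $C$-Lipschitz. It moves the points of $z(M)$ by at most $C\ell$, and those of $\iota(B)$ by at most $C(\epsilon+\ell)$. So, for $\epsilon$ small, the composition $P$ of all the $P_j$ is defined on a fixed thinner tubular neighborhood $\mathscr O'$, and there
\[
|P(y)-y|\leq C\big(\ell+\mathrm{dist}(y,z(M))\big).
\]
If $\mathscr O'$ is thin enough and $\Pi y\in B_j(1)$, then all the intermediate images of $y$ lie over $B_j(2)$. There $P_j$ factors through $\C^m$. Hence $P$ has rank at most $2m$ everywhere, and $P^*\Omega^n=0$. The homotopy formula for the linear homotopy from $P$ to the identity gives a smooth form $\Upsilon$ on $\mathscr O'$ with
\[
\di\Upsilon=\Omega^n,\qquad|\Upsilon(y)|\leq C\big(\ell+\mathrm{dist}(y,z(M))\big).
\]
The form $\lambda_0\wedge\di\lambda_0^m-\varpi^*\Upsilon$ is closed on $\varpi^{-1}(\mathscr O')$, where $W$ and $W^0$ are homotopic. Also $\iota^*\Upsilon=0$, as $\dim B=2m$. Therefore
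\begin{equation}\label{euler}
\vol(\alpha')-\vol(\alpha_0)=\int_Mz^*\Upsilon .
\end{equation}

\emph{Step 3: Localization.} Let $(\chi_j)$ be a partition of unity on $B$, with $\chi_j$ positive on $\overline{B_j(3)}$ and supported in $B_j(4)$. We regard it as a partition of unity on $\mathscr O'$ through $\Pi$. Lemma \ref{local} with $U=x_j(B_j(5))$, $\omega=\xi_j^*\omega_0$ and $\mu=\mu_j$ gives
\[
\int_M(\chi_j\circ z)\,z^*\Upsilon=\int_M(\chi_j\circ z)\,\mathscr T(\alpha',\beta_j)+O(E^{1+\gamma}).
\]
Sum over $j$, use \eqref{euler}, and add $\vol(\alpha)-\vol(\alpha')=\int_M\mathscr T(\alpha,\alpha')$. The exact term in \eqref{cocycle} contributes $O(\ell E)$ after integration by parts, so
\[
\vol(\alpha)-\vol(\alpha_0)=\sum_j\int_M(\chi_j\circ z)\,\mathscr T(\alpha,\beta_j)+O(E^{1+\gamma})\geq c\sum_j\int_{M_j(2)}w_j-CE^{1+\gamma},
\]
by \eqref{positive}. Let $E$ decrease to $\sum_j\int_{M_j(9)}w_j$. By Lemma \ref{compare}, the last term is absorbed by the previous one when $\epsilon$ is small.
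\end{proof}

\section{The systolic inequality}

\begin{proof}[Proof of Theorem \ref{main1}]
Take the charts and $L$ from Proposition \ref{mainprop1}, then $\epsilon$ from Proposition \ref{mainprop2}, and finally $\delta$ small. Since $|\di f|\leq C\sqrt\delta$, Proposition \ref{mainprop2} applies to $\tilde\alpha:=f\alpha_0/T_*$. As $T_{\min}(\tilde\alpha)\leq1$, we obtain
\[
\sys(f\alpha_0)=\sys(\tilde\alpha)\leq\frac1{\vol(\tilde\alpha)}\leq\frac1{\vol(\alpha_0)}=\sys(\alpha_0).
\]
If equality holds, then $w_j=0$ and $\tilde\alpha=\di\hat t_j+\hat x_j^*\lambda_0$ on $M_j(2)$. Thus $\di\hat x_j\wedge\di\tilde\alpha^m=0$ and $(\di\hat t_j-\tilde\alpha)\wedge\di\tilde\alpha^m=0$. This means that the Reeb flow of $\tilde\alpha$ preserves $\hat x_j$ and increases $\hat t_j$ at unit speed. The level sets of $\hat x_j$ are circles on which $\hat t_j$ has degree one. So all orbits are closed with minimal period $1$, and $f\alpha_0$ is Zoll.

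Conversely, if $f\alpha_0$ is Zoll, then its period is $T_*$. The integers $1/\sys(f\alpha_0)=\vol(\tilde\alpha)$ and $1/\sys(\alpha_0)=\vol(\alpha_0)$ differ by $O(\delta)$, so they coincide.
\end{proof}

\section{Sharpness of the constant}\label{sharpsec}

We derive Theorem \ref{main2} from a statement about Hamiltonian systems. The reduction by rescaling is the one used in \cite{abe25}.

\begin{prop}\label{shears}
For all $m\geq1$ and $\theta>\pi$ there is a smooth compactly supported function $H$ on $\T\times\C^m$ such that $D_x^2H\geq-\theta I$, the integral of $H$ is positive, and all $1$-periodic orbits have non-positive action.
\end{prop}

\begin{proof}
The function $\vartheta(c):=2\pi-3\arccos\frac{c-1}2$ is increasing on $[0,3)$, with $\vartheta(0)=0$ and $\vartheta(2)=\pi$. In this proof, $c$ is a fixed number in $(2,3)$ with $\vartheta(c)<\theta$. Let $\zeta:=e^{-2\pi i/3}$, and choose $e_1,e_2=\zeta e_1,e_3=\zeta^2e_1$ in the first factor $\C$ of $\C^m$ with $\omega_0(e_1,e_2)=-c$. For $t\in[\frac{j-1}3,\frac j3)$, put $\ell_t(x):=e_j\cdot x$.

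\emph{Step 1: Three shears.} Consider the Hamiltonian $3h(\ell_t(x))$, where $h$ is smooth and $h''\geq-1$. On the $j$-th time interval, $\ell_t$ has a constant value $p_j$ along an orbit, and the orbit moves by $h'(p_j)\,ie_j$. So the orbit is closed if and only if the numbers $h'(p_j)$ have a common value $y$. In this case it is a triangle of signed area $-cy^2/2$, and $p_1+p_2+p_3=-cy$.

Put $u_j:=p_j+y$, so that $u_1+u_2+u_3=(3-c)y$. The convex function $p\mapsto h(p)+\frac12(p-u_j)^2$ is minimal at $p_j$. Hence the action is
\begin{equation}\label{action}
\sum_jh(p_j)+\frac c2y^2=\sum_j\min_p\Big(h(p)+\frac12(p-u_j)^2\Big)-\frac{(u_1+u_2+u_3)^2}{2(3-c)} .
\end{equation}
In particular, it is non-positive whenever $h\leq0$.

Fix $0<a<\frac{c-2}{2c}$ and define
\[
A:=\{\pm(1-a)\}+2\Z,\qquad h_0:=-\tfrac12\,\mathrm{dist}(\cdot,A)^2 .
\]
The function $h_0+p^2/2$ is convex, and the mean value of $h_0$ is $\bar h=-\frac16\big((1-a)^3+a^3\big)$. Let $h\leq0$ be a mollification of $h_0$ with $|h-h_0|\leq\sigma$. It has the same mean value.

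Define $q(u):=\frac12(u-v)(v'-u)$ for $u$ between consecutive points $v<v'$ of $A$. Testing with $p=(v+v')/2$ shows that the $j$-th minimum in \eqref{action} is at most $\sigma-q(u_j)$. So the action is at most $3\sigma-\inf\Phi$, where
\[
\Phi(u_1,u_2,u_3):=\sum_jq(u_j)+\frac{(u_1+u_2+u_3)^2}{2(3-c)} .
\]
If two of the $u_j$ are not in $A$, move them with their sum fixed. Then $\Phi$ is concave until one of them reaches $A$. In computing the infimum we may therefore assume $u_1,u_2\in A$, so that $u_1+u_2\in\{0,\pm2a\}+2\Z$. As $q$ is $2$-periodic and $q(u)\geq\frac12((1-a)^2-u^2)$ for all $u$, we get
\[
\inf\Phi\geq\min_{u\in\R,\ |v|\leq2a}\Big(\frac{(1-a)^2-u^2}2+\frac{(u-v)^2}{2(3-c)}\Big)=\frac{(1-a)^2}2-\frac{2a^2}{c-2} .
\]
Consequently,
\[
\inf\Phi+3\bar h\geq\frac a2-\frac{c\,a^2}{c-2}>0 .
\]
For $\sigma$ small there is thus a number $b>-\bar h$ such that all $1$-periodic orbits of $3h(\ell_t)$ have action at most $-3b$.

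\emph{Step 2: Cutting off.} Choose compactly supported cut-off functions $\chi_1,\chi_2:\C^m\to[0,1]$ with $\chi_1=1$ on $\mathrm{supp}\,\chi_2$ and $\bar h\int\chi_1+b\int\chi_2>0$. For large $R$ set
\[
H^R_t(x):=3\chi_1(x/R)\,h(\ell_t(x))+3b\,\chi_2(x/R).
\]
Then $R^{-2m}\int H^R$ has a positive limit, and $H_t^R+\frac32\ell_t^2$ has Hessian at least $-O(1/R)$.

Take $1$-periodic orbits of $H^R$ with $R\to\infty$. After translations by vectors $x$ with $e_j\cdot x\in2\Z$ for all $j$, a subsequence converges, together with the actions, to a periodic orbit of $3s_1h(\ell_t)+3bs_2$. Here $s_1,s_2\in[0,1]$, and $s_1=1$ unless $s_2=0$. By Step 1 the limit has non-positive action. So the actions of all $1$-periodic orbits of $H^R$ are at most $o(1)$.

\emph{Step 3: Making the Hessian bound isotropic.} Let $N^s_t$ be the linear flow of $-\frac{3s}2\ell_t^2$, for $s\in[0,1]$. It acts only on the first factor $\C$, as do all linear maps in this step. The three shears are conjugate by $\zeta$, so $N^s_1=(\zeta^{-1}N^s_{1/3})^3$. The trace of $\zeta^{-1}N^s_{1/3}$ on $\C$ is $sc-1\in(-2,2)$. Hence there is a smooth path $C_s\in SL_2(\R)$ with $C_0=I$ which conjugates this map to the rotation by $\arccos\frac{sc-1}2$. It follows that
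\[
\Lambda^s_t:=e^{-i\vartheta(sc)t}\,C_s(N^s_t)^{-1}C_s^{-1},\qquad t\in[0,1],
\]
is a family of loops based at $I$, with $\Lambda^0_t=I$. The path $(N^s_t)^{-1}$ has a non-negative quadratic Hamiltonian. So the Hamiltonian of each loop has Hessian at least $-\vartheta(c)$.

We make $\Lambda^1$ compactly supported. Let $K^s_t$ be the quadratic Hamiltonian generating $s\mapsto\Lambda^s_t$. Let $\beta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and put $\mu(x):=\beta(\eta\log|x|)$ with $\eta>0$ small. Let $\psi_t$ be the time-one map of the $s$-dependent Hamiltonian $\mu(x)K_t^{s\mu(x)}(x)$. Then $\psi_t$ is a compactly supported Hamiltonian loop, equal to $\Lambda^1_t$ near the origin.

If $\mu$ were constant, $\psi_t$ would be $\Lambda^\mu_t$. After rescaling any given point $x\neq0$ to unit length, $\mu$ is $O(\eta)$-close to a constant in $C^\infty$ on any fixed annulus. The Hessian of the Hamiltonian of $\psi_t$ is invariant under this rescaling, so it is at least $-\vartheta(c)-O(\eta)$. Fix $\eta$ so that this number exceeds $-\theta$. Conjugating by a dilation of order $R$, we arrange that $\psi_t=\Lambda^1_t$ on a ball containing the images under $C_1$ of the supports of all $H^R_t$.

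Let $\phi_t$ be the flow of $H^R$, and let $\tilde H^R$ be the compactly supported Hamiltonian of $\psi_t\circ C_1\phi_tC_1^{-1}$. Outside the image of that ball under $\psi_t$, it is the Hamiltonian of $\psi_t$. Inside, the isotopy is $e^{-i\vartheta(c)t}C_1(N_t^1)^{-1}\phi_tC_1^{-1}$, and $(N^1_t)^{-1}\phi_t$ is generated by $(H_t^R+\frac32\ell_t^2)\circ N^1_t$. Thus $D_x^2\tilde H^R\geq-\theta'$ for some $\theta'<\theta$ and all large $R$.

The actions of the fixed points and the integral of a compactly supported Hamiltonian depend only on its time-one map, and they are invariant under symplectic conjugation \cite{ms17}. They are therefore the same for $\tilde H^R$ and $H^R$.

\emph{Step 4: Conclusion.} The support of $\tilde H^R$ lies in $\ball(0,CR)$. Let $\chi_3$ be a radial cut-off function equal to $1$ near $\overline{\ball(0,C)}$. Fix $\sigma'>0$ with $\sigma'\int\chi_3<\lim R^{-2m}\int H^R$, and take $R$ so large that all actions are less than $\sigma'$. A small mollification in $t$ makes $\tilde H^R$ smooth. It preserves the Hessian bound and the integral, and by compactness of the set of orbits it keeps the actions below $\sigma'$.

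Finally, subtract $\sigma'\chi_3(x/R)$. The integral stays positive, and the orbits in $\ball(0,CR)$ now have negative action. Outside this invariant ball the Hamiltonian is autonomous and non-positive, with Hessian $O(R^{-2})$. So its $1$-periodic orbits there are constant and have non-positive action.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $H$ from Proposition \ref{shears} for some constant in $(\pi,\theta)$, and set $H^\epsilon_t(y):=\epsilon^2H_t(y/\epsilon)$. Choose a Darboux chart with $g=|\di x|^2+a\,\di t^2$ along $\{x=0\}$. Define $f_\epsilon$ by the equation $f_\epsilon=1-H^\epsilon_t(\sqrt{f_\epsilon}\,x)$ in the chart, and by $f_\epsilon=1$ elsewhere. By the implicit function theorem, $f_\epsilon=1-\epsilon^2F_\epsilon(t,x/\epsilon)$ with $F_\epsilon\to H$ in $C^\infty$. So $f_\epsilon$ is bounded in $C^2$, tends to $1$ in $C^1$, and satisfies $\nabla^2f_\epsilon\leq\theta g$ for small $\epsilon$.

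By Lemma \ref{model}, the closed orbits of $f_\epsilon\alpha_0$ in the chart that wind once have period at least $1$. Those that wind more often have period at least $2-o(1)$. The orbits outside the support of $f_\epsilon-1$ have period $1$. Hence $T_{\min}(f_\epsilon\alpha_0)=1$, while
\begin{equation}\label{deficit}
\vol(f_\epsilon\alpha_0)=\vol(\alpha_0)-n\,\epsilon^{2n}\int H\,\di t\wedge\omega_0^m<\vol(\alpha_0).
\end{equation}
This proves the theorem.
\end{proof}

\section{Convex domains}

It remains to translate the two theorems to convex bodies. On $S^{2n-1}$, the form $\alpha_0:=\lambda_0/\pi$ is Zoll of period $1$. If $g_0$ is the round metric, then $g:=g_0/\pi$ is adapted. For a smooth convex body $K$ with radial function $\sqrt f$, we have $\sys(K)=\sys(f\alpha_0)$ and $\sys(\alpha_0)=1$.

If $K$ tends to $B^{2n}$ in the Hausdorff distance, then $f\to1$ in $C^1$ by convexity. With $\varrho=\sqrt f$, the first fundamental form of $\partial K$ is $\varrho^2g_0+\di\varrho^2$ and the second is
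\[
\mathrm{II}=\frac{\varrho^2g_0+2\,\di\varrho^2-\varrho\nabla^2\varrho}{\sqrt{\varrho^2+|\di\varrho|^2}} .
\]
So, up to errors tending to zero with $\|f-1\|_{C^1}$, a lower bound $\kappa$ on the principal curvatures is equivalent to
\begin{equation}\label{dictionary}
\nabla^2f\leq2\pi(1-\kappa)\,g .
\end{equation}
The condition $2\pi(1-\kappa)<k_0\pi$ of Theorem \ref{main1} reads $\kappa>1-k_0/2$. Every convex body can be approximated by smooth ones with the same orthogonal symmetries, so in what follows it suffices to consider smooth bodies.

\begin{proof}[Proof of Corollary \ref{cor1}]
Combine \eqref{dictionary} with Theorem \ref{main1} for $k_0=1$ and with Theorem \ref{main2}. For $\theta<2\pi$, the domains given by the latter are uniformly convex.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The first assertion is the case $k_0=2$. Next, let $K=-K$ be within distance $\delta$ of $B^{2n}$, and fix $s\in(0,1)$. The function $f_s:=1+(1-s)(f-1)$ satisfies $\nabla^2f_s\leq(2\pi(1-s)+o(1))g$. For $\delta$ small in terms of $s$, it therefore defines a symmetric convex body $K_s$ with $\sys(K_s)\leq1$. Since $(1-Cs\delta)K_s\subset K\subset(1+Cs\delta)K_s$, monotonicity gives $\sys(K)\leq1+Cs\delta$. As $s$ is arbitrary, $\varsigma_{\mathrm{sym}}(\delta)=1+o(\delta)$.

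For the last assertion, take $\theta\in(\pi,2\pi)$ in the proof of Theorem \ref{main2}. The perturbation has height $O(\epsilon^2)$ and is supported within $O(\epsilon)$ of a Hopf circle. Using unitary maps, we can place $c\,\epsilon^{-2m}$ disjoint copies of it on the sphere. The resulting body is convex and $O(\epsilon^2)$-close to $B^{2n}$, and its contact form has $T_{\min}=1$. By \eqref{deficit}, its systolic ratio is at least $1+c\epsilon^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
The first assertion is the case $k_0=3$, $\kappa=0$. For the second we adapt Ostrover's argument \cite{ghr22}. Let $K$ be $\Z_k$-invariant with $k\geq3$. Rescale it so that $B^{2n}$ is the largest centered ball in $K$, and let $z\in\partial K\cap\partial B^{2n}$. The supporting hyperplanes at the points of $\Z_kz$ show that the orthogonal projection of $K$ to $\C z$ lies in a regular $k$-gon circumscribed about the unit disk. Hence $c_{\mathrm{EHZ}}(K)\leq\pi\cos^{-2}(\pi/k)$.

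If $\sys(K)>1$, it follows that $\vol(K)\leq\cos^{-2n}(\pi/k)\,\vol(B^{2n})$. Since $K$ is convex and contains $B^{2n}$, for large $k$ this places $K$ in the neighborhood given by the first assertion, a contradiction.
\end{proof}

\appendix

\section{Appendix: Gray's theorem without loss of derivatives}\label{appgray}

The following lemma is used only to compare Theorem \ref{main1} with \cite{ab23,abe25}, where the contact structure is allowed to vary.

\begin{lem}
If $\|\alpha-\alpha_0\|_{C^2}\leq\delta$ is small, there is a diffeomorphism $\psi$ of $M$ such that $\psi^*\alpha=f\alpha_0$ with $\|f-1\|_{C^2}\leq C\delta$.
\end{lem}

\begin{proof}
For $s\in[0,1]$, let $\gamma_s$ be the mollification of $\alpha-\alpha_0$ at scale $s$, taken in charts with an even kernel and multiplied by a cut-off function of $s$, so that $\gamma_0=\alpha-\alpha_0$ and $\gamma_1=0$. Then
\[
\|\gamma_s\|_{C^2}\leq C\delta,\qquad\|\gamma_s\|_{C^3}\leq C\delta/s,\qquad\|\dot\gamma_s\|_{C^j}\leq C\delta s^{1-j}\quad(j=0,1,2).
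\]
Gray's vector field $Y_s$ for the path $\alpha_0+\gamma_s$ satisfies the same bounds as $\dot\gamma_s$. Its flow $\psi_s$, normalized by $\psi_1=\mathrm{id}$, is bounded in $C^1$ and has $C^2$-norm at most $C(1+|\log s|)$. If $R_s$ is the Reeb vector field of $\alpha_0+\gamma_s$, then $\psi_0^*\alpha=f\alpha_0$ with
\[
\log f=-\int_0^1\dot\gamma_s(R_s)\circ\psi_s\,\di s .
\]
Differentiate twice. All terms of the integrand are bounded by $C\delta(1+|\log s|)$, except the one containing $(\nabla^2\dot\gamma_s)\circ\psi_s$. In that term we integrate by parts in $s$. The result is $O(\delta)$, because $|\nabla^2\gamma_s|+|\nabla^3\gamma_s|\,|Y_s|\leq C\delta$ and the $s$-derivatives of $R_s\circ\psi_s$ and $\di\psi_s$ are bounded.
\end{proof}

\end{document}
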